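\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{quest}{Question}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ST}{\mathrm{T}^1}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
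\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Totally geodesic submanifolds in pinched curvature]{Limiting distributions of totally geodesic submanifolds in pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed smooth Riemannian manifold whose curvature is negative and strictly $1/4$-pinched. We show that the closure of a complete totally geodesic submanifold of dimension at least two is a closed totally geodesic submanifold $N$, and that $N$ has constant curvature if its dimension is larger. Under the geodesic flow, pieces of horospheres of the submanifold equidistribute on average in the unit tangent bundle of $N$. Sequences of closed totally geodesic submanifolds have limiting distributions of the same kind.

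In particular, unless $M$ has constant curvature, finitely many proper closed totally geodesic submanifolds contain all the proper complete ones of dimension at least two. This carries theorems of Ratner, Shah and Mozes--Shah to variable curvature. Under the pinching hypothesis it proves, in every codimension and without analyticity, the finiteness conjectured by Filip, Fisher and Lowe.

The proof classifies the $u$-Gibbs measures of the geodesic flow along totally geodesic submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

On a flat torus, the image of a linear subspace is dense and uniformly distributed in a subtorus. On a closed hyperbolic manifold this fails for geodesics, whose closures can be fractal, but it holds again from dimension two on. Ratner \cite{Ra2} and Shah \cite{Sh91} showed that the closure of a complete totally geodesic submanifold is a closed totally geodesic submanifold. Mozes and Shah \cite{MS} showed that the volume measures of closed ones can only converge to measures of the same type. Later Shah \cite{Sh09} proved that these measures are also the limiting distributions of analytic curves under the geodesic flow.

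The proofs rest on the transitive action of $\SO(n,1)$, while the statements make sense for any metric. We ask what remains when the curvature varies and there is no group.

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq3$ whose sectional curvature satisfies
\begin{equation}\label{eq:pinch}
-\Lambda^2\leq K\leq-\lambda^2<0,\qquad \Lambda<2\lambda .
\end{equation}
Totally geodesic submanifolds are connected, complete and immersed, and $M$ counts as one. Two of them are identified if they have the same tangent planes. One is \emph{contained} in another if this holds for suitable lifts to the universal cover $\tilde M$. One is \emph{closed} if it can be parametrized by a compact manifold.

\begin{theo}\label{thm:closure}
Let $\Sigma$ be a totally geodesic submanifold of $M$ of dimension $k\geq2$. There is a closed totally geodesic submanifold $N$ such that the tangent planes of $\Sigma$ form a dense subset of $\Gr_k(TN)$. In particular the closure of $\Sigma$ in $M$ is $N$. If $\dim N>k$, then $N$ has constant curvature.
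\end{theo}

This comes from a statement about limiting distributions. Let $g_t$ be the geodesic flow.

\begin{theo}\label{thm:horo}
Let $\Sigma$ and $N$ be as above, and let $B$ be a ball in an unstable horosphere of $\ST\Sigma$. Then for every continuous function $f$ on $\ST M$,
\[
\lim_{T\to\infty}\frac1{T\vol(B)}\int_0^T\!\!\int_Bf(g_ty)\,dy\,dt=\int_{\ST N}f(v)\,dv,
\]
where $dv$ is the normalized Liouville measure of $N$.
\end{theo}

\begin{cor}\label{cor:curves}
Suppose that $\Sigma$ is not closed. Then its universal cover $\tilde\Sigma$ has constant curvature. Let $\psi:[0,1]\to\ST\tilde\Sigma$ be an analytic curve whose forward endpoint at infinity is not constant. There is a closed totally geodesic submanifold $M_1$ of constant curvature such that for every continuous $f$ on $\ST M$,
\[
\lim_{t\to\infty}\int_0^1f(g_t\psi(s))\,ds=\int_{\ST M_1}f(v)\,dv .
\]
\end{cor}

Next we consider sequences of closed submanifolds.

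\begin{theo}\label{thm:sequence}
Let $N_i$ be distinct closed totally geodesic submanifolds of dimension $k\geq2$. After passing to a subsequence, they are all contained in a closed totally geodesic submanifold $N$ of constant curvature, and their tangent planes equidistribute in $\Gr_k(TN)$.
\end{theo}

A proper closed totally geodesic submanifold of dimension at least two is \emph{maximal} if it is contained in no other proper closed one.

\begin{theo}\label{thm:finite}
If $M$ has infinitely many maximal closed totally geodesic submanifolds, then after rescaling it is an arithmetic hyperbolic manifold. If $M$ does not have constant curvature, then every totally geodesic submanifold of dimension $2\leq k<n$, closed or not, is contained in one of the finitely many maximal ones.
\end{theo}

For example, the second assertion applies to every metric satisfying \eqref{eq:pinch} on the manifolds of Gromov and Thurston \cite{GT}, which carry no hyperbolic metric. The constant $2$ in \eqref{eq:pinch} is sharp for Theorems~\ref{thm:closure} and~\ref{thm:finite}. Indeed, a closed complex hyperbolic surface has $\Lambda=2\lambda$ and contains dense complex geodesics.

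\begin{rem}
The closest earlier work is that of Filip, Fisher and Lowe \cite{FFL}. They treat \emph{hypersurfaces} for \emph{real-analytic} metrics of negative curvature, with no pinching. They show that infinitely many closed totally geodesic hypersurfaces force constant curvature, and that in most dimensions a single non-closed one does too. Their proof uses the structure of analytic sets. They ask about smooth metrics, and they conjecture that infinitely many maximal submanifolds of any dimension at least two force local symmetry. Theorem~\ref{thm:finite} proves this under \eqref{eq:pinch}.

Zeghib \cite{Ze} had treated embedded hypersurfaces, and Payne \cite{Pa} extended the closure theorem to locally symmetric spaces. Once the curvature is constant, arithmeticity is the theorem of Bader, Fisher, Miller and Stover \cite{BFMS}; see also \cite{MM} for $n=3$.
\end{rem}

\subsection{Reformulation in terms of a flow on a lamination}

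Let $\cZ_k\subset\Gr_k(TM)$ be the set of planes $P\subset T_pM$ for which $\exp_p:P\to M$ is totally geodesic. It is compact, and it is laminated by the tangent lifts of the totally geodesic submanifolds, which we call \emph{leaves}. We write $\Sigma=\Sigma_P$ for $P$ with the pulled-back metric. This is the universal cover of the leaf. Put
\[
\cX_k=\{(X,P):P\in\cZ_k,\ X\in P,\ |X|=1\}.
\]
Parallel transport along the geodesic $\gamma_x$ of $X$ defines a flow on the points $x=(X,P)$, again written $g_t$. Let $W(x)$ and $W^-(x)$ be the unstable and stable horospheres of $x$ in $\ST\Sigma$. Define a measure on $W(x)$ by
\[
dm_x(y)=\lim_{t\to\infty}\frac{\operatorname{Jac}(g_{-t}|W)(y)}{\operatorname{Jac}(g_{-t}|W)(x)}\,d\!\vol(y).
\]
An invariant probability measure on $\cX_k$ is \emph{$u$-Gibbs} if its conditional measures along $W$ are proportional to the $m_x$. It is \emph{$s$-Gibbs} if its image under $(X,P)\mapsto(-X,P)$ is $u$-Gibbs.

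We use three standard consequences of bounded distortion; see \cite{PS}, \cite[\S11.2]{BDV}, and \cite{Al} for foliated geodesic flows. Weak limits of $u$-Gibbs measures are $u$-Gibbs. So are almost all ergodic components of a $u$-Gibbs measure. So is every limit, as $T\to\infty$, of the measures
\begin{equation}\label{eq:nuT}
\nu_T=\frac1{T\vol(B)}\int_0^T(g_t)_*(\vol|_B)\,dt,\qquad B\subset W(x)\text{ a ball}.
\end{equation}

For a closed totally geodesic $N$ with $\dim N\geq k$, let $\mu_N$ be the following probability measure on flags. Choose a point of $N$ by volume, then a tangent $k$-plane $P$ uniformly, then a unit vector $X\in P$ uniformly. All the results above will be deduced from the next one.

\begin{theo}\label{thm:main}
Let $2\leq k\leq n$. Every ergodic $u$-Gibbs measure on $\cX_k$ equals $\mu_N$ for a closed totally geodesic submanifold $N$. If $\dim N>k$, then $N$ has constant curvature.
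\end{theo}

The first step of the proof creates the missing group. Two infinitesimal totally geodesic deformations of a leaf define a Killing field on it. From this we show in \S\ref{sec:def} that a leaf with a contracting deformation is hyperbolic. The last step, in \S\ref{sub:enlarge}, shows that one extra direction of invariance integrates to a totally geodesic submanifold.

The remaining tools are adapted from elsewhere. The vanishing of invariant tensors under pinching goes back to Kanai \cite{Ka}. The linear coordinates of \S\ref{sec:lin} are those of \cite{GK,Sa}. The drift argument of \S\ref{sec:inv} follows Ratner \cite{Ra1} and the account in \cite{Ei}. Its combination with entropy follows \cite{MT,EM}. The function used in \S\ref{sec:sing} is a logarithmic variant of those in \cite{EMM}. A general extra-invariance theorem for $u$-Gibbs measures is given in \cite{BEFR}; we do not use it.

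\section{Infinitesimal deformations of the leaves}\label{sec:def}

Our convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. With $S_XY=R(X,Y)X$, the Jacobi equation reads $J''=S_{\dot\gamma}J$. Unstable Jacobi fields grow, and stable ones decay, at rates in $[\lambda,\Lambda]$. We count the zero field as both. A bounded Jacobi field perpendicular to its geodesic is zero. Along a geodesic of a leaf, $S_X$ preserves the tangent and the normal bundle of the leaf. We also use two further facts.
\begin{itemize}
\item[(HP)] Under \eqref{eq:pinch}, the stable and unstable subbundles of the geodesic flow are $C^1$ (Hirsch and Pugh \cite{HP}).
\item[(V)] A measurable flow-invariant section of a bundle with no zero Lyapunov exponent vanishes almost everywhere. This follows from Poincar\'e recurrence.
\end{itemize}

For $P\in\cZ_k$, let $\fr=\fr(P)$ be the space of smooth normal fields $J$ on $\Sigma$ that are Jacobi fields along every geodesic of $\Sigma$. We call them \emph{deformations}. The Jacobi equation gives the symmetric part of $\nabla^2J$, and the Ricci and Bianchi identities give its skew part. Together they give
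\begin{equation}\label{eq:J}
\nabla^2_{X,Y}J=R(X,J)Y\qquad(X,Y\in T\Sigma).
\end{equation}
So $J$ is determined by $J(p)$ and $\nabla J(p)$. The norm $\|J\|_p=|J(p)|+|\nabla J(p)|$ has uniformly Lipschitz logarithm on $\Sigma$.

\begin{lemma}\label{lem:null}
Let $0\neq J\in\fr$ and $x\in\ST\Sigma$. The set of $y\in W(x)$ such that $J$ is stable along $\gamma_y$ has volume zero.
\end{lemma}

\begin{proof}
If $J$ is stable along a ray, then by \eqref{eq:J} the derivative of $\nabla J$ along it is integrable. So $\|J\|$ is bounded on the ray, and on every asymptotic ray. Hence if $J$ is stable towards two points of $\partial\Sigma$, it vanishes on the geodesic joining them.

Let $p$ be a zero of $J$. A nonzero Jacobi field has at most one zero, so the zero set of $J$ is $\exp_p(\ker\nabla J(p))$. Thus all the boundary points in question are seen from $p$ in a proper great subsphere of $\ST_p\Sigma$. By (HP) they correspond to a null subset of $W(x)$.
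\end{proof}

A deformation $J$ moves a frame of $P$: the base point moves by $J(p)$, and a frame vector $Y$ by $\nabla_YJ$. Call this tangent vector $v_J$. Equation \eqref{eq:J} says that $v_J$ is invariant under the derivative of parallel transport along geodesics of $\Sigma$. It is also invariant under rotations of the frame. Let $\cT_P\subset T_P\Gr_k(TM)$ be spanned by the tangent space of the leaf and the vectors $v_J$. We use the same letter for its preimage in a bundle of flags or frames.

\begin{lemma}\label{lem:quad}
There is a Borel function $C:\cZ_k\to[1,\infty)$ such that
\[
\dist(v,\cT_P)\leq C(P)|v|^2\qquad\text{whenever }\exp_Pv\in\cZ_k .
\]
If $\fr(P)=0$, the leaf of $P$ contains a neighbourhood of $P$ in $\cZ_k$.
\end{lemma}

\begin{proof}
Near $P$, the set $\cZ_k$ is the common zero set of a family of smooth functions of $P'$. These are the components of the second fundamental form of $\exp|_{P'}$ at its individual points. A vector $v$ induces a variation of $\exp|_P$ with some normal part $J$. The derivative of the second fundamental form in this variation is $\nabla^2_{X,X}J-R(X,J)X$. So the common kernel of the differentials is $\cT_P$. Finitely many of them already have this kernel, and Taylor's formula gives the estimate. The best constant is a Borel function.

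If $\fr(P)=0$, slide a nearby point of $\cZ_k$ along its leaf to a point $\exp_Pv$ with $v\perp\cT_P$ small. The estimate gives $v=0$.
\end{proof}

\subsection{Standard deformations}

Suppose that $\Sigma$ has constant curvature $-c^2$. A normal field $e$ is \emph{standard} if it is parallel and $S_Xe=c^2|X|^2e$ for all $X\in T\Sigma$. Let $E$ be the space of standard fields. If the curvature of $\Sigma$ is not constant, put $E=0$.

Let $\cL$ be the $(k+1)$-dimensional space of functions on $\Sigma$ with $\nabla^2\ell=c^2\ell\ip{\cdot,\cdot}$. The subbundle spanned by $E$ is parallel, and is preserved by the symmetric operators $S_X$. Therefore
\[
\fr=\fs\oplus\fq,\qquad \fs=\cL\otimes E,\qquad \fq=\{J\in\fr:J\perp E\}.
\]
Applying \eqref{eq:J} to $\ell e$ gives
\begin{equation}\label{eq:std}
R(X,e)Y=c^2\ip{X,Y}e\qquad(X,Y\in T\Sigma,\ e\in E).
\end{equation}

Fix an ergodic $u$-Gibbs measure $\nu$. Then $\fq$ is a measurable bundle over $\cX_k$. The flow acts on it by moving the point at which the norm is taken. Let $\fq^0(x)$ consist of the elements vanishing along $\gamma_x$. For these, $\nabla J$ is parallel along $\gamma_x$ by \eqref{eq:J}, so the flow is isometric on $\fq^0$. The quotient $\fq/\fq^0$ embeds in the normal Jacobi fields along $\gamma_x$. By the Oseledets theorem, almost everywhere
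\[
\fq=\fq^-\oplus\fq^0\oplus\fq^+ ,
\]
where the exponents of $\fq^\pm$ lie in $\pm[\lambda,\Lambda]$.

\subsection{Basic proposition}

\begin{prop}\label{prop:basic}
We have $\fq^-=0$ almost everywhere. If $\nu$ is also $s$-Gibbs, then $\fq=0$ almost everywhere.
\end{prop}

\begin{proof}
Call a point \emph{good} if it satisfies the finitely many almost sure statements used below. For almost every $x$, good points are dense in $W=W(x)$. For $y\in W$ with base point $p$, we identify $T_yW$ with $V_y=X^\perp\cap T_p\Sigma$.

\smallskip\emph{Step 1: boundary values.}
The space $\fq^+$ consists of the $J$ whose norm tends to zero along $\gamma_y(t)$ as $t\to-\infty$. The space $\fp=\fq^0\oplus\fq^+$ consists of those whose norm stays bounded. Neither depends on $y\in W$.

Let $L(y)$ be the space of $J\in\fq$ that are stable along $\gamma_y$. For every $y\in W$ we have $L(y)\cap\fp=\fq^0(y)$ and $L(y)\cap\fq^+=0$. At good points $L(y)=\fq^-\oplus\fq^0$. Since $\dim L(y)$ is upper semicontinuous,
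\[
\fq=L(y)\oplus\fq^+\qquad\text{for all }y\in W.
\]
Let $F_J(y)\in\fq^+$ be the second component of $J$. By (HP), $F_J:W\to\fq^+$ is $C^1$. It is constant if $J\in\fq^+$.

If $J\in\fp$, then $J-F_J(y')$ vanishes along $\gamma_{y'}$ for every $y'\in W$. Differentiating in $y'$ gives, for $J\in\fq^0(y)$,
\begin{equation}\label{eq:dF}
\nabla_{Y(t)}J=\bigl(dF_J(Y)\bigr)(\gamma_y(t))\qquad(Y\in V_y,\ t\in\R),
\end{equation}
where $Y(t)$ is the unstable Jacobi field with $Y(0)=Y$.

On $\fq^-(y)$, the map $(J,Y)\mapsto dF_J(Y)$ is an invariant section of $(\fq^-)^*\otimes T^*W\otimes\fq^+$. The exponents of this bundle are at least $2\lambda-\Lambda>0$. By (V), at good points,
\begin{equation}\label{eq:dF0}
dF_J(y)=0\qquad(J\in\fq^-(y)).
\end{equation}

A nonzero element of $\fq^+$ vanishes nowhere on $\gamma_y$. So $\ip{w,w'}_y=\ip{w(p),w'(p)}$ is an inner product on $\fq^+$, depending smoothly on $y$.

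\smallskip\emph{Step 2: Killing fields.}
For $J,w\in\fq$, consider the one-form on $\Sigma$
\[
\kappa_{J,w}(Z)=\ip{\nabla_ZJ,w}-\ip{J,\nabla_Zw}.
\]
Its value on the velocity of a geodesic is the Wronskian of two Jacobi fields, which is constant. So $\kappa_{J,w}$ is dual to a Killing field of $\Sigma$. In particular it restricts to a Jacobi field on every geodesic.

Let $w\in\fq^+$, let $y$ be good, and consider this restriction to $\gamma_y$.
\begin{itemize}
\item If $J\in\fq^+$, it decays backwards at a rate at least $2\lambda>\Lambda$, so it is zero.
\item If $J\in\fq^-(y)$, it grows in both directions at a rate at most $\Lambda-\lambda<\lambda$, so it is tangent to $\gamma_y$.
\item If $J\in\fq^0(y)$, it is $Z\mapsto\ip{\nabla_ZJ,w}$.
\end{itemize}
Comparing with \eqref{eq:dF} and \eqref{eq:dF0}, we obtain
\begin{equation}\label{eq:kill}
\ip{dF_J(Y),w}_y=\kappa_{J,w}(Y)\qquad(J\in\fq,\ w\in\fq^+,\ Y\in V_y).
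\end{equation}
By continuity this holds for all $y\in W$. The right side is smooth in $y$, so every $F_J$ is smooth.

Now let $y$ be good and $J\in\fq^-(y)$. Differentiate \eqref{eq:kill} along a curve $\sigma$ in the horosphere with $\dot\sigma(0)=Y$. Since $\kappa=\kappa_{J,w}$ is Killing and vanishes on $V_y$,
\[
\frac d{ds}\kappa(\dot\sigma)\Big|_{s=0}=\kappa(\nabla_Y\dot\sigma)=-\kappa(X)\ip{AY,Y}.
\]
Here $A=\nabla X$ is the shape operator of the horosphere, which is positive definite. Define $w_J\in\fq^+$ by $\ip{w_J,w}_y=\kappa_{J,w}(X)$ for all $w\in\fq^+$. Then
\begin{equation}\label{eq:hess}
d^2F_J(Y,Y')=-\ip{AY,Y'}\,w_J .
\end{equation}

\smallskip\emph{Step 3: rotations about a geodesic.}
For $y\in W$ put $Q(y)=\{J:F_J(y)=0,\ dF_J(y)=0\}$. By \eqref{eq:dF}, $Q(y)\cap\fp=0$. At good points $Q(y)=\fq^-(y)$. By semicontinuity, $\fq=Q(y)\oplus\fp$ for all $y$, and this splitting is smooth.

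Let $y_s$ be a curve in $W$ through a good point $y$, with velocity $Y$. Given $J\in\fq^-(y)$, let $J_s\in Q(y_s)$ be congruent to $J$ modulo $\fp$. Differentiate the two equations defining $Q(y_s)$ and use \eqref{eq:hess}. This gives
\begin{equation}\label{eq:rot}
\dot J\in\fq^0(y),\qquad dF_{\dot J}(Y')=\ip{AY,Y'}\,w_J .
\end{equation}

Assume for a contradiction that $\fq^-\neq0$. Suppose that $w_J=0$ for all $J\in\fq^-(y)$ and almost every $y$. Then $\dot J=0$ at all good points, so $Q$ is constant on $W$. This contradicts Lemma~\ref{lem:null}. By ergodicity, for almost every $y$ there is therefore $J\in\fq^-(y)$ with $w:=w_J\neq0$. By \eqref{eq:rot}, for every $\theta\in V_y^*$ there is $J_\theta\in\fq^0(y)$ with $dF_{J_\theta}(y)=\theta\otimes w$.

\smallskip\emph{Step 4: the leaf is hyperbolic.}
The tensors $\nabla J_\theta$ are parallel along $\gamma_y$. So \eqref{eq:dF} shows that $w(\gamma_y(t))$, and all unstable Jacobi fields $Y(t)$ tangent to $\Sigma$, are parallel fields multiplied by one and the same function $j(t)$. Thus the Jacobi operator of $\Sigma$ along $\gamma_y$ is the scalar $j''/j$.

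The Killing field $\kappa_{J,w}$ is tangent to $\gamma_y$, and $\kappa_{J,w}(X)=\ip{w,w}_y\neq0$. It generates isometries of $\Sigma$ translating $\gamma_y$. Hence $j''/j$ is a constant $c^2$, and by ergodicity $c$ is almost surely constant.

By density the same holds along all $\gamma_y$ with $y\in W$. So the metric of $\Sigma$ is $dt^2+e^{2ct}g_0$ on $\R\times W$. Its curvature is bounded as $t\to-\infty$, which forces $g_0$ to be flat. Therefore $\Sigma$ has constant curvature $-c^2$.

\smallskip\emph{Step 5: $w$ is standard.}
Now $W$ is a Euclidean space. The Hessian of $F_J$, for $J\in\fq^0$, is an invariant section of $(\fq^0)^*\otimes(T^*W)^{\otimes2}\otimes\fq^+$. The exponents of this bundle are at most $\Lambda-2\lambda<0$. By (V), $F_J$ is affine for every $J\in\fp$.

Hence $J_\theta=\phi w$, where $\phi$ is the function on $\Sigma$ equal to $\theta(y'-y)$ on $\gamma_{y'}$. Both $w$ and $\phi w$ satisfy \eqref{eq:J}. With $\ell=e^{ct}$, both $\ell$ and $\phi\ell$ belong to $\cL$. So for all $Z\in T\Sigma$,
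\[
2\,d\phi(Z)\nabla_Zw+\nabla^2\phi(Z,Z)w=0,\qquad
2\,d\phi(Z)d\ell(Z)+\nabla^2\phi(Z,Z)\ell=0 .
\]
For $\theta\neq0$ the vectors $Z$ with $d\phi(Z)\neq0$ are dense. It follows that $e=w/\ell$ is parallel. Then \eqref{eq:J} for $w$ gives $S_Ze=c^2|Z|^2e$. So $e$ is standard, which contradicts $0\neq w\perp E$. This proves that $\fq^-=0$.

If $\nu$ is also $s$-Gibbs, then $\fq^+=0$ by symmetry. Every $J\in\fq$ then vanishes along $\gamma_y$ for a dense set of $y\in W$, so $J=0$.
\end{proof}

\section{Linear coordinates and entropy}\label{sec:lin}

Let $\cB$ be either the manifold of all flags $(X,P)$ in $TM$, or a bundle of orthonormal frames whose first vector is $X$ and whose first $k$ vectors span $P$. Fix a Riemannian metric on $\cB$. Parallel transport defines a smooth flow $g_t$ on $\cB$, which is an isometric extension of the geodesic flow.

There is a continuous invariant splitting $T\cB=E^-\oplus E^0\oplus E^+$. The derivative $Dg_t$ is bounded on $E^0$. The bundles $E^-$ and $E^+$ project isomorphically onto the stable and unstable Jacobi fields. Let $\cW^\pm(x)$ be the corresponding invariant manifolds.

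The Lipschitz constant of $g_t$ is at most $Ce^{\Lambda|t|}$. Summing the errors made in unit time steps, we get for $t\geq0$
\begin{equation}\label{eq:duh}
d(g_t\exp v,\ \exp Dg_tv)\leq C\sum_{0\leq j\leq t}e^{\Lambda(t-j)}|Dg_jv|^2,
\end{equation}
as long as the vectors involved are bounded. The same holds in negative time.

\begin{lemma}\label{lem:lin}
For $v\in E^+(x)$ there is a unique point $\Phi^+_x(v)$ such that
\[
d\bigl(g_{-t}\Phi^+_x(v),\ \exp Dg_{-t}v\bigr)=O(e^{-2\lambda t})\qquad(t\to\infty).
\]
The map $\Phi^+_x:E^+(x)\to\cW^+(x)$ is a homeomorphism. It is jointly continuous in $(x,v)$, and $g_t\Phi^+_x=\Phi^+_{g_tx}Dg_t$. Reversing time defines $\Phi^-_x:E^-(x)\to\cW^-(x)$.
\end{lemma}

\begin{proof}
Uniqueness holds because $\Lambda<2\lambda$, and it implies equivariance. By \eqref{eq:duh}, the points $g_T\exp Dg_{-T}v$ converge as $T\to\infty$, locally uniformly in $(x,v)$. The limit has the stated property.

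Conversely let $y\in\cW^+(x)$, and write $g_{-t}y=\exp_{g_{-t}x}v_t$ for large $t$. Then $|Dg_1v_{t+1}-v_t|=O(e^{-2\lambda t})$. So $Dg_tv_t$ converges to a vector $v$, and $|Dg_{-t}v-v_t|=O(e^{-2\lambda t})$. This defines a continuous inverse.
\end{proof}

The same construction can be done inside a leaf. By uniqueness, $\Phi^-_x$ therefore maps $T_xW^-(x)$ onto $W^-(x)$.

\begin{lemma}\label{lem:pairs}
Let $\nu$ be an ergodic $u$-Gibbs measure. Let $x\in\cB$ lie over a $\nu$-typical point, and let $v\in E^-(x)$. If the plane of $\Phi^-_x(v)$ belongs to $\cZ_k$, then the Jacobi field of $v$ takes its values in $T\Sigma\oplus E$.
\end{lemma}

\begin{proof}
By recurrence, the function $C$ of Lemma~\ref{lem:quad} is bounded on $g_tx$ along a sequence $t\to\infty$. At these times $\dist(Dg_tv,\cT)=O(e^{-2\lambda t})$. Since $\cT$ is invariant, $\dist(v,\cT)=O(e^{(\Lambda-2\lambda)t})$. So $v\in\cT$.

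The normal part of its Jacobi field is thus the restriction to $\gamma_x$ of some $J\in\fr$. The $\fq$-component of $J$ is stable along $\gamma_x$. It vanishes there by Proposition~\ref{prop:basic}.
\end{proof}

The next lemma is the argument of \cite[\S6]{LY} and \cite[\S9]{MT}, in the form we need.

\begin{lemma}\label{lem:ent}
Let $f=g_{t_0}$ preserve an ergodic probability measure $\nu$ on $\cB$, with entropy $h$. Let $\cW(x)$ be the unstable manifolds of $f$. Suppose that almost every $x$ is measurably assigned a Radon measure $m_x$ on $\cW(x)$, whose support $\cF(x)$ contains $x$. Suppose that $m_y$ is proportional to $m_x$ for $y\in\cF(x)$, and that $f_*m_x=e^{-\chi(x)}m_{fx}$ with $\chi$ bounded.
\begin{enumerate}
\item If the conditional measures of $\nu$ along $\cF$ are proportional to the $m_x$, then $h\geq\int\chi\,d\nu$.
\item Suppose that $y\in\cF(x)$ for all $x,y$ in a conull set with $y\in\cW(x)$. Then $h\leq\int\chi\,d\nu$. Equality implies that the conditional measures along $\cF$ are proportional to the $m_x$.
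\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{LS} and \cite[Corollary~5.3]{LY}, there is a measurable partition $\zeta$ with the following properties. Almost every atom $\zeta(x)$ is a bounded neighbourhood of $x$ in $\cW(x)$. The partitions $f^{-j}\zeta$ increase to the partition into points. Finally $H(f^{-j}\zeta\mid\zeta)=jh$.

Let $p_x$ be the normalized restriction of $m_x$ to $\zeta(x)$. Then
\[
-\log p_x\bigl((f^{-1}\zeta)(x)\bigr)=\chi(x)+\log m_x(\zeta(x))-\log m_{fx}(\zeta(fx)).
\]
The coboundary on the right is bounded below, so its integral is zero. The same computation for $f^j$ gives
\[
-\int\log p_x\bigl((f^{-j}\zeta)(x)\bigr)\,d\nu=j\int\chi\,d\nu .
\]

In case (1), the $p_x$ are the conditional measures for a refinement of $\zeta$. Further conditioning decreases entropy, so $\int\chi\,d\nu\leq h$.

In case (2), $p_x$ is essentially constant on each atom of $\zeta$. Jensen's inequality gives $jh\leq j\int\chi\,d\nu$. Equality means that $p_x$ and the conditional measure on $\zeta(x)$ agree on the atoms of $f^{-j}\zeta$. Let $j\to\infty$, and then apply powers of $f$.
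\end{proof}

For an ergodic flow, all but countably many of the maps $g_{t_0}$ are ergodic. So the lemma can always be applied, with either sign of $t_0$.

\begin{lemma}\label{lem:leaf}
If $\nu$ is both $u$-Gibbs and $s$-Gibbs and is carried by one leaf $N$, then $N$ is closed and $\nu=\mu_N$.
\end{lemma}

\begin{proof}
The weak unstable and strong stable foliations of $\ST N$ are $C^1$ and complementary. Along both, $\nu$ has the same conditional measures as the Liouville measure. So it is proportional to the Liouville measure in every product box, and hence globally. Thus $N$ has finite volume. Its injectivity radius is at least that of $M$, so $N$ is compact.
\end{proof}

The integer $m=\dim E$ is almost surely constant. We can now treat the case $m=0$.

\begin{prop}\label{prop:m0}
Let $\nu$ be an ergodic $u$-Gibbs measure with $m=0$. Then $\nu=\mu_N$ for a closed leaf $N$.
\end{prop}

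\begin{proof}
Let $\chi$ and $\chi^-$ be the logarithmic Jacobians of $f=g_{t_0}$ on $W$ and of $f^{-1}$ on $W^-$, where $t_0>0$. Their integrals are equal, since the geodesic flow of a leaf preserves volume. Lemma~\ref{lem:ent}(1) gives $h\geq\int\chi\,d\nu$.

By Lemma~\ref{lem:pairs}, typical points with $y\in\cW^-(x)$ satisfy $y\in W^-(x)$. So Lemma~\ref{lem:ent}(2) applies to $f^{-1}$, and equality holds in it. Thus $\nu$ is $s$-Gibbs.

By Proposition~\ref{prop:basic}, $\fr=\fq=0$ almost everywhere. By Lemma~\ref{lem:quad}, only countably many leaves have $\fr=0$. By ergodicity $\nu$ is carried by one of them, and Lemma~\ref{lem:leaf} applies.
\end{proof}

\section{Invariance under additional flows}\label{sec:inv}

In this section $\nu$ is an ergodic $u$-Gibbs measure with $m\geq1$. Rescale the metric so that almost every leaf has curvature $-1$. Then $\lambda\leq1$ and $\Lambda<2$.

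Let $\cB$ be the bundle of orthonormal frames $x=(X,Y_1,\dots,Y_{k-1},e_1,\dots,e_m)$. Write $\bar x$ for the first $k$ vectors. Let $\cS\subset\cB$ be the compact set of frames such that $\bar x$ spans a leaf of curvature $-1$ and the $e_j$ extend to standard fields.

The group $H=\SO(k,1)^\circ$ acts on $\cS$ by moving $\bar x$ in the hyperbolic space $\Sigma$ and keeping the $e_j$ parallel. Its one-parameter subgroups are restrictions of smooth flows on $\cB$. These flows move the base point in a direction of $P$, rotate $\bar x$, and transport the $e_j$ in parallel.

Lift $\nu$ to $\cS$ by choosing the frames uniformly. Since $\nu$ is $u$-Gibbs, the lift is invariant under $g_t$ and under the expanding horospherical subgroup of $H$. By Mautner's lemma, so are almost all of its $g_t$-ergodic components. Fix such a component $\hat\nu$ that projects to $\nu$.

\subsection{Translations}

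Identify $\V=\R^{k-1}\oplus\R^m$ with the span of the $Y_i$ and $e_j$. For $x\in\cS$ and $w\in\V$, the fields $e^{\pm t}w$ are Jacobi fields along $\gamma_x$. Let $U^\pm_w(x)\in E^\pm(x)$ be the corresponding vectors. Define continuous maps $\tau^\pm_w:\cS\to\cB$ by
\[
\tau^\pm_wx=\Phi^\pm_x\bigl(U^\pm_w(x)\bigr).
\]
We have $Dg_tU^\pm_w=e^{\pm t}U^\pm_w$, and so $g_t\tau^\pm_w=\tau^\pm_{e^{\pm t}w}g_t$. By \eqref{eq:duh},
\begin{equation}\label{eq:tau}
d\bigl(g_{\mp t}\tau^\pm_wx,\ \exp(e^{-t}U^\pm_w(g_{\mp t}x))\bigr)=O(e^{-2t}|w|^2).
\end{equation}
By uniqueness in Lemma~\ref{lem:lin}, the $\tau^\pm_w$ with $w\in\R^{k-1}$ form the two horospherical subgroups of $H$. Moreover,
\begin{equation}\label{eq:add}
\tau^\pm_{w'}\tau^\pm_wx=\tau^\pm_{w+w'}x\qquad\text{if }x\in\cS\text{ and }\tau^\pm_wx\in\cS .
\end{equation}
To see this, note that $U^+_{w'}$ is the vector tangent to $\cW^+$ whose base point moves by $w'$. It is therefore Lipschitz along $\cW^+$. So by \eqref{eq:tau}, the two sides of \eqref{eq:add} are $O(e^{-2t})$ apart at time $-t$. Hence they are equal. The stable case is symmetric.

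Let $e\in\R^m$, and let $Z$ be a vector of the frame. Let $\beta^\pm_Z$ be the covariant derivative of $Z$ in the direction $U^\pm_e$. As a function of $g_tx$ it is bounded. The variation formula for parallel frames gives
\begin{equation}\label{eq:beta}
(\beta^\pm_Z)'\pm\beta^\pm_Z=R(X,e)Z .
\end{equation}
By \eqref{eq:std}, it follows that $\beta^\pm_X=\pm e$ and $\beta^\pm_{Y_i}=0$.

Let $\cY_x\subset T_x\cB$ consist of the vectors $v$ that move $\bar x$ by a vector tangent to its $H$-orbit plus a vector $v_J$, where $J=\sum\ell_je_j$ and $\ell_j\in\cL$. This bundle over $\cS$ is invariant under the derivatives of the flows above. By the preceding paragraph it contains all the $U^\pm_w$. For $v\in\cY_x$ put
\[
v^\pm=\tfrac12(J\pm\nabla_XJ)(p)\in\R^m .
\]
Then
\begin{equation}\label{eq:dec}
v=U^+_{w^+}+U^-_{w^-}+v^0,
\end{equation}
where $v^0\in E^0$, and $w^\pm\in\V$ has $\R^m$-component $v^\pm$. In particular $|Dg_tv|\leq Ce^{|t|}|v|$.

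Let $u_s=\tau^+_{sY_1}\in H$. Along this flow the base point moves by $Y_1$, and $\nabla X=Y_1$, $\nabla Y_1=-X$. Using $\nabla^2\ell=\ell\ip{\cdot,\cdot}$, we find
\begin{equation}\label{eq:poly}
(Du_sv)^+=v^++s\nabla_{Y_1}J+s^2v^- .
\end{equation}

\subsection{Drift}

For $\hat\nu$-almost every $x$, the forward averages along $u_sx$ converge to a measure $\mu_x$. We have $\mu_{u_sx}=\mu_x$ and $\int\mu_x\,d\hat\nu=\hat\nu$. Put
\[
G(x)=\{w\in\V:(\tau^+_w)_*\mu_x=\mu_x\}.
\]
By \eqref{eq:add} this is a closed subgroup, and $G(g_tx)=e^tG(x)$. By recurrence it has no discrete part. By ergodicity it is almost surely a fixed subspace $G$.

Let $E_1\subset\R^m$ be the projection of $G$, and put $\V_1=\R^{k-1}\oplus E_1$. Then $\hat\nu$ is invariant under $\tau^+_w$ for all $w\in\V_1$.

\begin{prop}\label{prop:drift}
There are compact sets $K\subset\cS$, of measure arbitrarily close to $1$, with the following property. Let $x_i,y_i\in K$ with $d(x_i,y_i)\to0$. Let $v_i\in\cY_{x_i}$ and $\delta_i\to0^+$ satisfy
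\[
|v_i|=O(\delta_i),\qquad d(\bar y_i,\overline{\exp v_i})=O(\delta_i^2),\qquad v_i^-/\delta_i\to e .
\]
Then $e\in E_1$.
\end{prop}

\begin{proof}
Choose a compact set $K_0$ of large measure on which $\mu_x$ exists, depends continuously on $x$, and has $G(x)=G$. Let $K$ be the set of $x\in K_0$ such that, for every $R>0$, we have $u_sx\in K_0$ for at least $9/10$ of the $s\in[0,R]$. It is compact, and it has large measure by the maximal ergodic theorem.

We may assume that $x_i,y_i\to x$. Define $t_i$ by $e^{2t_i}\delta_i=1$. Choose $s_i\in[1/2,1]$ such that both
\[
x_i^*=g_{t_i}u_{s_i}g_{-t_i}x_i=u_{s_ie^{t_i}}x_i\qquad\text{and}\qquad y_i^*=u_{s_ie^{t_i}}y_i
\]
lie in $K_0$. Pass to a subsequence along which $s_i\to s$, $x_i^*\to x^*$ and $y_i^*\to y^*$. Then $\mu_{x^*}=\mu_x=\mu_{y^*}$.

Choose $y_i'\in\cB$ with $\bar y_i'=\bar y_i$ and $d(y_i',\exp v_i)=O(\delta_i^2)$. Our flows transport the last $m$ vectors of $y_i$ and of $y'_i$ in parallel along the same path. So the images of these two frames remain $o(1)$ apart, and we may follow $y'_i$ instead of $y_i$.

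Put $\delta_i'=e^{t_i}\delta_i=e^{-t_i}$ and $v_i'=Du_{s_i}Dg_{-t_i}v_i\in\cY$. Then $|v_i'|=O(\delta_i')$. By \eqref{eq:duh} and $\Lambda<2$, the point $u_{s_i}g_{-t_i}y_i'$ is within $O(\delta_i'^2)$ of $\exp v_i'$. Applying \eqref{eq:duh} again, for $0\leq t\leq t_i$,
\[
d\bigl(g_tu_{s_i}g_{-t_i}y_i',\ \exp Dg_tv_i'\bigr)=O(e^{2t}\delta_i'^2).
\]
By \eqref{eq:dec}, $Dg_tv_i'=e^tU^+_{w_i}+O(\delta_i')$ with $|w_i|=O(\delta_i')$. We may assume that $e^{t_i}w_i\to w$. By \eqref{eq:poly}, the $\R^m$-component of $e^{t_i}w_i$ is
\[
s_i^2e^{2t_i}v_i^-+O(e^{t_i}\delta_i),
\]
which tends to $s^2e$.

Take $t=t_i-r$ with $r$ fixed, and let $i\to\infty$. We get
\[
d\bigl(g_{-r}y^*,\ \exp(e^{-r}U^+_w(g_{-r}x^*))\bigr)=O(e^{-2r}).
\]
So $y^*=\tau^+_wx^*$. By \eqref{eq:add}, $u_\sigma y^*=\tau^+_wu_\sigma x^*$ for all $\sigma$. Averaging over $\sigma$ gives $(\tau^+_w)_*\mu_{x^*}=\mu_{y^*}$. Hence $w\in G(x)=G$, and $e\in E_1$.
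\end{proof}

\begin{cor}\label{cor:opp}
The measure $\hat\nu$ is invariant under $\tau^-_w$ for all $w\in\V_1$. In particular it is $H$-invariant, and $\nu$ is $s$-Gibbs.
\end{cor}

\begin{proof}
Let $x,y\in\cS$ be typical points with $y\in\cW^-(x)$. By Lemma~\ref{lem:pairs}, $y=\tau^-_wx$ for some $w\in\V$. Take $K$ of measure greater than $1/2$. There are times $t_i\to\infty$ at which both $g_{t_i}x$ and $g_{t_i}y$ lie in $K$. By \eqref{eq:tau}, Proposition~\ref{prop:drift} applies with $\delta_i=e^{-t_i}$ and $v_i=e^{-t_i}U^-_w$. It gives $w\in\V_1$.

Now use Lemma~\ref{lem:ent}, taking for $m_x$ the image of Lebesgue measure on $\V_1$ under $w\mapsto\tau^\pm_wx$. Part (1), for $g_{t_0}$, gives $h\geq t_0\dim\V_1$. Part (2), for $g_{-t_0}$, gives the opposite inequality. So equality holds, and the conditional measures on the sets $\{\tau^-_wx:w\in\V_1\}$ are Lebesgue. These sets then lie in $\supp\hat\nu$, and by \eqref{eq:add} the measure is invariant. Finally, the two horospherical subgroups generate $H$.
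\end{proof}

\begin{cor}\label{cor:zero}
If $E_1=0$, then $\nu=\mu_N$ for a closed leaf $N$.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:opp} and Proposition~\ref{prop:basic}, $\fq=0$. So $\cY_x=\cT$ for almost every $x$. By Lemma~\ref{lem:leaf} and ergodicity, it suffices to show that some leaf has positive measure. Suppose that none does.

Fix a compact ball $\Omega$ about the identity of $H$, and take $K$ of measure close to $1$. There is a compact set $K'$ of positive measure with three properties: $\cY=\cT$ on $K'$; the function $C$ of Lemma~\ref{lem:quad} is bounded on $K'$; and for each $x\in K'$ we have $hx\in K$ for at least $9/10$ of the $h\in\Omega$. The set $K'$ meets uncountably many leaves. So there are $x_i,y_i\in K'$ on distinct leaves with $d(x_i,y_i)\to0$.

Choose $h_i\in H$, tending to the identity, such that the displacement from $\bar x_i$ to $h_i\bar y_i$ is orthogonal to the $H$-orbit of $\bar x_i$. Let $\delta_i>0$ be its length. By Lemma~\ref{lem:quad}, up to $O(\delta_i^2)$ this displacement is the projection of some $v_i\in\cY_{x_i}$ with $|v_i|=O(\delta_i)$. The deformation $J_i$ attached to $v_i$ has norm comparable to $\delta_i$.

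For $J\neq0$, the function $h\mapsto(Dh\,v)^-$ depends only on $J$, is analytic, and is not identically zero. By compactness of the unit sphere of $\cL\otimes\R^m$, there is $c_0>0$ such that $|(Dh\,v_i)^-|\geq c_0\delta_i$ for at least $9/10$ of the $h\in\Omega$. For large $i$ we can choose such an $h$, depending on $i$, for which also $hx_i\in K$ and $hh_iy_i\in K$. Proposition~\ref{prop:drift}, applied to a subsequence of these pairs, gives a nonzero element of $E_1$. This is a contradiction.
\end{proof}

\subsection{Geometric description of the measure}\label{sub:enlarge}

\begin{prop}\label{prop:enlarge}
Let $e\in E_1$ be a unit vector, and let $\hat\nu'$ be the distribution of the $(k+1)$-frame $(\bar x,e)$ under $\hat\nu$. Every frame in $\supp\hat\nu'$ spans a plane of $\cZ_{k+1}$ whose leaf has curvature $-1$. The measure $\hat\nu'$ is invariant under the resulting action of $\SO(k+1,1)^\circ$.
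\end{prop}

\begin{proof}
Let $x\in\supp\hat\nu$. Along $\gamma_x$ put $\rho=R(X,e)e+X$, which is perpendicular to $X$. By \eqref{eq:beta}, $\beta^\pm_e=\mp X+\eta^\pm$, where $\eta^\pm$ are bounded, perpendicular to $X$, and satisfy
\begin{equation}\label{eq:eta}
(\eta^\pm)'\pm\eta^\pm=\rho .
\end{equation}
The curves $s\mapsto\tau^\pm_{se}x$ lie in $\cS$, and by \eqref{eq:tau} they have velocity $U^\pm_e$. On $\cS$ we have the identity $R(X,e)X=e$. Differentiating it along the two curves gives
\[
(\nabla_eR)(X,e)X+(S_X-1)\eta^\pm\pm\rho=0 .
\]
So $\Delta=\eta^+-\eta^-$ satisfies $(S_X-1)\Delta=-2\rho$. On the other hand, \eqref{eq:eta} gives $\Delta''=\Delta-2\rho$. Hence $\Delta''=S_X\Delta$. Thus $\Delta$ is a bounded perpendicular Jacobi field, and so $\Delta=0$. It follows that $\rho=0$, and then $\eta^\pm=0$ by \eqref{eq:eta}.

Therefore, on $(k+1)$-frames, $\tau^\pm_{se}$ follows the smooth vector field that moves the base point by $e$, with
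\[
\nabla X=\pm e,\qquad\nabla e=\mp X,\qquad\nabla Y_i=0 .
\]
The smooth vector fields whose flows preserve $\hat\nu'$ form a linear space. Half the difference of our two fields generates the rotations in the plane of $X$ and $e$. These rotations and $\SO(k)$ generate $\SO(k+1)$. So $\hat\nu'$ is invariant under $\SO(k+1)$, as well as under $g_t$.

Let $\Pi$ be spanned by a frame in $\supp\hat\nu'$. By this invariance, every hyperplane of $\Pi$ is tangent to a leaf of curvature $-1$. Since $k\geq2$, we get $R(Z,Z')Z=Z'$ for all orthonormal $Z,Z'\in\Pi$. By polarization, $R$ preserves $\Pi$ and is the hyperbolic curvature tensor on it. The same holds for the parallel translates of $\Pi$ along geodesics tangent to it.

We conclude by Cartan's classical argument. The Jacobi fields $J$ of radial variations in $\exp\Pi$ lie in the translates of $\Pi$, which are therefore the tangent spaces of $\exp\Pi$. If $Z$ is a radially parallel tangent field, then $D_tD_sZ=R(\dot\gamma,J)Z$ is tangent, and hence so is $D_sZ$. Thus $\exp\Pi$ is totally geodesic, of curvature $-1$. Finally, $\SO(k+1)$ and $g_t$ generate $\SO(k+1,1)^\circ$.
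\end{proof}

\section{Behaviour of the measures near closed submanifolds}\label{sec:sing}

For a closed totally geodesic submanifold $N$, let $\cX_N$ be the set of flags in $\cX_k$ tangent to $N$.

\begin{prop}\label{prop:avoid}
Let $\nu_i\to\nu$ be measures on $\cX_k$ of one of the following two types.
\begin{enumerate}
\item[(a)] $\nu_i=\mu_{N_i}$, for closed $k$-dimensional $N_i$ not contained in $N$.
\item[(b)] $\nu_i=\nu_{T_i}$ as in \eqref{eq:nuT}, with $T_i\to\infty$, for a leaf not contained in $N$.
\end{enumerate}
Then $\nu(\cX_N)=0$.
\end{prop}

\begin{proof}
We may assume that $k\leq\dim N<n$. Work in $\tilde M$. For a lift $\tilde N$ of $N$, let $d_{\tilde N}(y)$ be the distance from the plane of $y$ to $\Gr_k(T\tilde N)$. Boundedly many lifts come near any given point. By Gronwall's inequality, $\log d_{\tilde N}$ is $C_0$-Lipschitz along leaves where $d_{\tilde N}\leq1$. It is finite on the leaves that carry the $\nu_i$.

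\smallskip\emph{Claim.} For every $\eta>0$ there are $L\geq1$ and $\epsilon_0>0$ such that, for every lift $\tilde N$, the set
\[
\{y:0<d_{\tilde N}(y)\leq\epsilon_0,\ \ d_{\tilde N}(g_Ly)<e^{\lambda L/2}d_{\tilde N}(y)\}
\]
meets every unit ball of every horosphere $W(x)$ in volume at most $\eta$.

Suppose not. Then there are counterexamples with $L_j\to\infty$, on leaves $\Sigma_j$ whose distance $d_j$ from $\tilde N$ at the ball is as small as we please in terms of $L_j$. After applying deck transformations and passing to a subsequence, $\tilde N$ is fixed and the balls converge to a ball in a leaf $\Sigma\subset\tilde N$.

Consider the displacement of $\Sigma_j$ normal to $\tilde N$, divided by $d_j$. Along each geodesic of $\Sigma_j$ it satisfies the Jacobi equation up to an error tending to zero. So a subsequence converges to a nonzero $J\in\fr(\Sigma)$. We take $d_j$ so small that the Jacobi equation remains accurate up to time $L_j$. Then at each point of the $j$-th exceptional set, the unstable component of the normalized displacement is $O(e^{-\lambda L_j/2})$.

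The upper limit of the exceptional sets has volume at least $\eta$, and $J$ is stable along the geodesics of its points. This contradicts Lemma~\ref{lem:null} and proves the claim.

\smallskip
Let $\cE\subset\cX_k$ be the image of the union of these sets over all lifts. By bounded distortion, $\nu_i(\cE)\leq C_1\eta$, with $C_1$ independent of $i$, $\eta$ and $L$. For small $\epsilon$ put
\[
\phi=\sum_{\tilde N}\log^+\bigl(\epsilon/d_{\tilde N}\bigr).
\]
Let $O_\epsilon$ be the open set where some $d_{\tilde N}$ is less than $\epsilon e^{-C_0L}$. It contains $\cX_N$. Let $A_\epsilon$ be the closed set where some $d_{\tilde N}$ lies in $[\epsilon e^{-C_0L},\epsilon e^{C_0L}]$.

Each term of $\phi$ changes by at most $C_0L$ in time $L$. Outside $\cE\cup A_\epsilon$, each term either stays zero or decreases by at least $\lambda L/2$. So wherever $\phi$ is finite,
\[
\phi\circ g_L-\phi\leq-\tfrac12\lambda L\,1_{O_\epsilon}+C_2L\,(1_\cE+1_{A_\epsilon}).
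\]
In case (a), the $\nu_i$-integral of the left side is zero. In case (b) it is at least $-O(1/T_i)$, because $\phi\geq0$ and $\phi$ is bounded on $\bigcup_{0\leq t\leq L}g_tB$. Passing to the limit,
\[
\tfrac12\lambda\,\nu(\cX_N)\leq C_2\bigl(C_1\eta+\nu(A_\epsilon)\bigr).
\]
Each point lies outside $A_\epsilon$ for all small $\epsilon$, so $\nu(A_\epsilon)\to0$. Now let $\eta\to0$.
\end{proof}

\section{Proofs of results stated in the Introduction}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
We use descending induction on $k$. If $m=0$, and in particular if $k=n$, apply Proposition~\ref{prop:m0}. If $m\geq1$ and $E_1=0$, apply Corollary~\ref{cor:zero}.

Otherwise Proposition~\ref{prop:enlarge} gives a measure $\hat\nu'$. Its projection $\nu'$ to $\cX_{k+1}$ is $u$-Gibbs, and it is ergodic because it is a factor of $\hat\nu$. By induction, $\nu'$ is the natural measure on the flags of a closed totally geodesic submanifold $N$. Every $(k+1)$-plane tangent to $N$ lies in a leaf of curvature $-1$, so $N$ has constant curvature. Since $\hat\nu'$ is $\SO(k+1)$-invariant, $\nu=\mu_N$.
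\end{proof}

There are only countably many closed totally geodesic submanifolds. Indeed, a lift of one is determined by the limit set of its stabilizer, which is a finitely generated subgroup of $\pi_1(M)$. So every $u$-Gibbs measure is a countable convex combination of measures $\mu_{N'}$ as in Theorem~\ref{thm:main}.

We also note that if $\Gr_k(TN')\subset\Gr_k(TN)$, then $N'$ is contained in $N$. For by Baire's theorem, an open set of planes tangent to a lift of $N'$ is tangent to a single lift of $N$.

\begin{proof}[\bf Proof of Theorems~\ref{thm:closure} and~\ref{thm:horo}]
Let $N$ be a closed totally geodesic submanifold of least dimension containing $\Sigma$; possibly $N=M$. Let $\nu$ be a limit of the measures \eqref{eq:nuT}. It is $u$-Gibbs and is supported in $\cX_N$.

If $\mu_{N'}$ occurs in $\nu$ with positive weight, then $N'$ is contained in $N$. By Proposition~\ref{prop:avoid}, $N'$ contains $\Sigma$. By minimality $N'=N$.

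Thus $\nu_T\to\mu_N$, and $N$ has constant curvature if $\dim N>k$. Projecting to $\ST M$ gives Theorem~\ref{thm:horo}. The support of $\mu_N$ projects onto $\Gr_k(TN)$, which gives Theorem~\ref{thm:closure}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:curves}]
Since $\Sigma$ is not closed, $\dim N>k$. So after rescaling, $N$ is a closed hyperbolic manifold. Now $\psi$ projects to an analytic curve in $\ST N$ with nonconstant forward endpoint. For such a curve in a hyperbolic manifold of finite volume, the assertion is \cite[Theorem~1.2]{Sh09}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sequence}]
Let $N$ be a closed totally geodesic submanifold of least dimension containing infinitely many $N_i$. Discard the other $N_i$. Since they are distinct, $\dim N>k$.

Each $\mu_{N_i}$ is $u$-Gibbs, hence so is any limit $\nu$. If $\mu_{N'}$ occurs in $\nu$ with positive weight, then $N'$ is contained in $N$. By Proposition~\ref{prop:avoid}, $N'$ contains infinitely many $N_i$. So $N'=N$. Hence $\mu_{N_i}\to\mu_N$, and $N$ has constant curvature.
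\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:finite}]
Suppose that there are infinitely many maximal submanifolds. Infinitely many have the same dimension. By Theorem~\ref{thm:sequence}, infinitely many of these are properly contained in a closed $N$ of constant curvature. By maximality $N=M$. By \cite[Theorem~1.1]{BFMS}, a finite volume hyperbolic manifold with infinitely many maximal totally geodesic submanifolds is arithmetic.

Suppose now that $M$ does not have constant curvature. By Theorem~\ref{thm:closure}, any totally geodesic submanifold of dimension $2\leq k<n$ is contained in a closed $N\neq M$. It is therefore contained in a maximal one, and there are finitely many of these by the first part.
\end{proof}

\section{Scope for generalization}

The pinching hypothesis enters through (HP), through the exclusion of resonances in Proposition~\ref{prop:basic}, and through the convergence in Lemma~\ref{lem:lin}. We make no claim when $\Lambda\geq2\lambda$. Compactness of $M$ is also used throughout. A version for finite volume would require a non-divergence estimate like the one in \cite[\S2]{Sh09}.

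Corollary~\ref{cor:curves} covers only curves tangent to a totally geodesic submanifold. For other curves we have no analogue of the finite-dimensional space $\fr$, and our method does not answer the following.

\begin{quest}
Let $M$ satisfy \eqref{eq:pinch}, and let $\psi$ be a smooth curve in $\ST M$ that is nowhere tangent to the weak stable foliation. What are the possible limiting distributions of $g_t\psi$? For a generic metric, is the Liouville measure the only one?
\end{quest}

\end{document}
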